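\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\bc}{\mathbf c}
\newcommand{\re}{\operatorname{Re}}

\title{The emptiness formation probability\\ of the XXZ chain with $\Delta\ge1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability $P_\Delta(m)$ that $m$ consecutive spins point up in the ground state of the antiferromagnetic XXZ chain. For every $\Delta>1$ we find its large $m$ asymptotics, including the multiplicative constant, with an exponentially small relative error. The proof deforms the pair potential of a gas on the unit circle linearly and integrates a differential identity exactly. As an application, we prove that the isotropic Heisenberg chain satisfies $P_1(m)^{-1/m^2}\to\Gamma(1/4)^2/(\pi\sqrt{2\pi})$. This is the Gaussian rate conjectured by Korepin, Lukyanov, Nishiyama and Shiroishi.
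\end{abstract}

\section{Introduction}

The subject of this paper is the large $m$ behavior of the emptiness formation probability
\begin{equation}\label{efp}
P_\Delta(m):=\lim_{L\to\infty,\ L\text{ even}}\Big\langle\Omega_L,\prod_{j=1}^m\frac{1+\sigma^z_j}{2}\,\Omega_L\Big\rangle .
\end{equation}
Here $\Omega_L$ is the normalized ground state, in the sector $\sum_j\sigma_j^z=0$, of
\[
H=\sum_{j\in\Z/L\Z}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big).
\]
For $\Delta>1$ we write
\[
\Delta=\tfrac12(q+q^{-1}),\qquad 0<q<1,\qquad t:=q^2,
\]
and we set $(z;p)_\infty:=\prod_{j\ge0}(1-zp^j)$. Our main result is the following.

\begin{theorem}[Large $m$ asymptotics of $P_\Delta(m)$]\label{main}
Let $\Delta>1$. There is $c=c(\Delta)>0$ such that, as $m\to\infty$,
\begin{equation}\label{asymp}
P_\Delta(m)=A_m\,C(\Delta)^{-m^2}\big(1+\mathcal O(e^{-cm})\big),
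\end{equation}
where
\[
C(\Delta)=q^{-1/2}\,\frac{(t^2;t^4)_\infty(t^3;t^4)_\infty}{(t;t^4)_\infty(t^4;t^4)_\infty},\qquad
A_m=\begin{cases}
\dfrac{1}{(-t;t^2)_\infty},& m\text{ even},\\[3mm]
\dfrac{(-t;t^2)_\infty}{2q^{1/2}(-t^2;t^2)_\infty^2},& m\text{ odd}.
\end{cases}
\]
\end{theorem}

In fact we obtain a convergent series for $P_\Delta(m)$, valid for every $m$, whose leading term is \eqref{asymp}; see \eqref{series}. This term is already accurate at $m=2$. The exact value $P_\Delta(2)$, which follows from the ground state energy, and $A_2C(\Delta)^{-4}$ both expand as $t-5t^2+15t^3+\mathcal O(t^4)$.

\subsection{History and related work}

The quantity \eqref{efp} was introduced by Korepin, Izergin, Essler and Uglov \cite{KIEU}. It can be written as an $m$-fold integral \cite{JMMN,KMT}. Evaluations for small $m$ at $\Delta=1$ pointed to Gaussian decay \cite{BK,BKNS}. In 2003, Korepin, Lukyanov, Nishiyama and Shiroishi \cite{KLNS} conjectured that $P_\Delta(m)\sim Am^{-\gamma}C^{-m^2}$ for $-1<\Delta\le1$, with explicit $C$ and $\gamma$. For the Heisenberg chain their values are
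\begin{equation}\label{klns}
C(1):=\frac{\Gamma(1/4)^2}{\pi\sqrt{2\pi}}=1.66925\ldots,\qquad\gamma=\frac1{12}.
\end{equation}
Kitanine, Maillet, Slavnov and Terras \cite{KMST3} obtained the Gaussian rate by a non-rigorous saddle point analysis of the integral.

The conjecture is known at two points. At $\Delta=0$ the spins are free fermions, and $P_0(m)$ is a Toeplitz determinant covered by Widom's theorem \cite{Widom,STN}. At $\Delta=1/2$ there is a product formula, conjectured in \cite{RS} and proved in \cite{KMST2}. For general $\Delta$, the best rigorous result that we know is due to Crawford, Ng and Starr \cite{CNS}. They proved upper and lower bounds of the form $e^{-\mathrm{const}\cdot m^2}$ with different constants. We know of no earlier proof of the exact rate for any $\Delta\ge1$. (The same name is used for a frozen corner in the six-vertex model with domain wall boundary conditions. That is a different quantity; see \cite{Li} for recent progress on it.)

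Our strategy comes from the work of Blackstone, Charlier and Lenells \cite{BCL}, which in turn builds on \cite{BWW}. They treat Toeplitz determinants whose equilibrium measure fills the unit circle. They replace the potential $V$ by $sV$ and integrate a differential identity from the known case $s=0$ to $s=1$. For $\Delta>1$, the integral for $P_\Delta(m)$ also describes a gas filling the circle, but this gas has an additional pair potential. We therefore deform the pair potential, as is done for positive log-gases in \cite{BGK}.

Our integrand contains an Izergin--Korepin determinant and need not be positive, so we cannot estimate the right-hand side of the differential identity by concentration of measure. Instead we solve the identity exactly. The initial value is an expansion in the spirit of the Geronimo--Case--Borodin--Okounkov formula \cite{GC,BO}. Murthy \cite{Mur} evolved that formula term by term in a similar way for other unitary matrix models. The main new ingredients are the expansion itself (Proposition \ref{initial}) and an energy estimate (Lemma \ref{energy}) which makes it converge along the whole deformation, for every $\Delta>1$.

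\subsection{Application: the Heisenberg antiferromagnet}

The error term in \eqref{asymp} is not uniform as $\Delta\downarrow1$. Nevertheless, a comparison inequality for the six-vertex model allows us to pass to the limit in the Gaussian rate.

\begin{theorem}[Gaussian rate at $\Delta=1$]\label{xxx}
We have
\[
\lim_{m\to\infty}\frac{\log P_1(m)}{m^2}=-\log\frac{\Gamma(1/4)^2}{\pi\sqrt{2\pi}} .
\]
\end{theorem}

\begin{remark}
Theorem \ref{xxx} proves the conjecture of \cite{KLNS} at $\Delta=1$ to leading order. We do not obtain the exponent $\gamma=1/12$, and we prove nothing for $|\Delta|<1$.
\end{remark}

\section{Differential identity}

In Sections 2--4, $\Delta>1$ is fixed and $\T$ is the unit circle. We write $d\mu$ for normalized arc length on a circle centered at $0$, and also for products of such measures. Let
\[
\phi(x):=\sum_{n\in\Z}q^{|n|}x^n=\frac{1-t}{(1-qx)(1-q/x)},\qquad
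\rho(x):=\sum_{n\in\Z}\frac{x^n}{q^n+q^{-n}},
\]
and $D_\ell(x):=\det[x_a^{\ell+b-1}]_{a,b=1}^m$. We start from the following known formula.

\begin{theorem}[From \cite{JMMN,KMT,KMST1,Koz}]
For $\Delta>1$,
\begin{multline}\label{multiple}
P_\Delta(m)=\lim_{y\to(1,\dots,1)}\frac{1}{m!\,|D_0(y)|^2}\int_{\T^m}
\frac{\prod_{a,b}|1-qx_a/y_b|^2}{\prod_{a,b}(1-tx_a/x_b)}\\
\times\det[\phi(x_a/y_b)]\,\det[\rho(x_a/y_b)]\,d\mu(x),
\end{multline}
where $y\in\T^m$ has distinct entries and $a,b$ run from $1$ to $m$.
\end{theorem}

This is the integral of \cite{JMMN,KMT}, symmetrized as in \cite{KMST1,KMST3} and written in the variables $x_a=e^{2i\lambda_a}$. The infinite volume limit in its Bethe ansatz derivation is justified in \cite{Koz}, as is the existence of the limit \eqref{efp} at $\Delta=1$.

Since $\phi$ is analytic near $\T$, the limit
\[
\Psi(x):=\lim_{y\to(1,\dots,1)}\frac{\det[\phi(x_a/y_b)]}{D_0(y)}
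\]
exists uniformly on $\T^m$. Put $p_n:=\sum_ax_a^n$ and $\gamma_n:=t^{2n}/(n(1-t^n))$. For $\ell\in\Z$, $N\ge1$, $s\in\mathbb C$ and $V=(V_n)_{1\le|n|\le N}\in\mathbb C^{2N}$, define
\[
Z_\ell^N(s,V):=\frac1{m!}\int_{\T^m}D_\ell(x)\Psi(x)\exp\Big(\sum_{n=1}^N\big(V_np_n+V_{-n}p_{-n}-s\gamma_np_np_{-n}\big)\Big)d\mu(x).
\]
Thus $V$ is a one-body potential and $s$ is the strength of the pair potential. We also set
\[
d_\ell:=\binom\ell2+\binom{\ell+m}2,\qquad
\Theta:=\sum_{\ell\in\Z}t^{\binom\ell2}=2(t;t)_\infty(-t;t)_\infty^2 .
\]

\begin{lemma}\label{reduction}
Let $V^*_{\pm n}:=mq^{3n}/(n(1-t^n))$ for $n\geq 1$. Then
\[
P_\Delta(m)=\frac{(t;t)_\infty^{m^2}}{\Theta}\sum_{\ell\in\Z}q^{d_\ell}\lim_{N\to\infty}Z^N_\ell(1,V^*).
\]
\end{lemma}

\begin{proof}
Insert the expansion \eqref{frob} of $\det[\rho(x_a/y_b)]$ in \eqref{multiple}, and use $|D_0(y)|^2=D_\ell(y)D_\ell(y^{-1})$. The factor $D_\ell(y^{-1})$ cancels, and $\det[\phi(x_a/y_b)]/D_\ell(y)\to\Psi(x)$. Moreover,
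\[
\prod_{a,b}\frac{(tx_a/x_b;t)_\infty}{1-tx_a/x_b}=\exp\Big(-\sum_{n\ge1}\gamma_np_np_{-n}\Big),
\]
\[
\prod_{b}\frac{|1-qx/y_b|^2}{(qx/y_b;t)_\infty(qy_b/x;t)_\infty}\to\frac1{(q^3x;t)_\infty^m(q^3/x;t)_\infty^m}=\exp\Big(\sum_{n\ne0}V^*_nx^n\Big).
\]
These limits and series converge uniformly on the torus. As $\sum_\ell q^{d_\ell}<\infty$ and $|D_\ell|=|D_0|$ on $\T^m$, dominated convergence applies.
\end{proof}

Differentiation under the integral sign gives our differential identity.

\begin{proposition}\label{diff}
The function $Z^N_\ell$ is entire in $(s,V)$, and
\begin{equation}\label{heat}
\partial_sZ^N_\ell=-\sum_{n=1}^N\gamma_n\,\partial_{V_n}\partial_{V_{-n}}Z^N_\ell .
\end{equation}
\end{proposition}

\section{Analysis at $s=0$}

In this section we expand $Z^N_\ell(0,V)$ in a series of contour integrals. We first introduce the contours and prove the estimate that controls all series in the paper.

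\subsection{Contours and an energy estimate}

For $0<r<t$, let $\Sigma$ be the union of the outer circle $|z|=1/r$ and the inner circle $|z|=r$. Each carries the measure $d\mu$. For $(z,w)\in\Sigma^k\times\T^k$, let
\[
e_n:=\sum_{i=1}^k(w_i^n-z_i^n),\qquad
\mathcal C(z,w):=\det\Big[\frac{z_i}{z_i-w_j}\Big]_{i,j=1}^k .
\]
Finally, set
\[
\beta_n:=\frac{t^{3n}}{(1-t^n)(1+t^{2n})},\qquad n\ge1.
\]

\begin{lemma}\label{energy}
There are $r_0\in(t^{5/4},t)$ and $K,\delta,\epsilon>0$ with the following property. Let $r\in(r_0,t)$, $k\ge0$, $\nu\in\mathbb R$ and $(z,w)\in\Sigma^k\times\T^k$. Let $b_n\in\mathbb C$ satisfy $\operatorname{dist}(b_n,[0,\beta_n])\le\delta\beta_n$ for all $n\geq1$. Then
\begin{equation}\label{bound}
q^{2\nu^2}\prod_{i=1}^k|z_i|^{-\nu-\frac12}\;\Big|\,\mathcal C(z,w)\exp\Big(-\sum_{n\ge1}\frac{b_n}{n}e_ne_{-n}\Big)\Big|\le K^ke^{-\epsilon(k^2+\nu^2)} .
\end{equation}
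\end{lemma}

\begin{proof}
Denote the $2k$ points by $\zeta_\alpha$. Give the $w_i$ the charge $\chi_\alpha=1$ and the $z_i$ the charge $\chi_\alpha=-1$. Cauchy's determinant formula reads
\[
\prod_i|z_i|^{-1/2}\,|\mathcal C(z,w)|=\prod_{\alpha<\alpha'}\Big(\frac{|\zeta_\alpha-\zeta_{\alpha'}|}{|\zeta_\alpha\zeta_{\alpha'}|^{1/2}}\Big)^{\chi_\alpha\chi_{\alpha'}} .
\]
Suppose two points have angle $\theta$ between them and ratio of moduli $\varrho\le1$. Then the quantity in parentheses equals $\varrho^{-1/2}|1-\varrho e^{i\theta}|$. Points on the same circle have the same charge, and there are at most $k^2$ such pairs. For these we use
\[
|1-e^{i\theta}|\le\lambda^{-1/2}|1-\lambda e^{i\theta}|,
\]
with $\lambda\in(0,1)$ to be chosen.

Suppose that $k_1$ of the $z_i$ are outer and $k_2$ are inner. For fixed $n$, let $f_0,f_1,f_2$ be the sums of $\chi_\alpha e^{in\arg\zeta_\alpha}$ over $\T$, the outer circle and the inner circle respectively. Expand the logarithms in Fourier series and add the diagonal terms $\alpha=\alpha'$. This bounds the left-hand side of \eqref{bound} by
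\begin{equation}\label{split}
(1-\lambda)^{-k}\Big[q^{2\nu^2}r^{\nu(k_1-k_2)+(k_1^2+k_2^2)/2}\lambda^{-k^2/2}\Big]\exp\Big(-\sum_{n\ge1}\frac{Q_n}{2n}\Big),
\end{equation}
where
\[
Q_n=\lambda^n\sum_{j=0}^2|f_j|^2+2r^n\re\big(\bar f_0(f_1+f_2)\big)+2r^{2n}\re(\bar f_1f_2)+2\re(b_ne_ne_{-n}),
\]
\[
e_n=f_0+r^{-n}f_1+r^nf_2,\qquad e_{-n}=\bar f_0+r^n\bar f_1+r^{-n}\bar f_2 .
\]

At $r=t$ and $\lambda=1$, the square bracket in \eqref{split} equals $q^{(k_1+\nu)^2+(k_2-\nu)^2}$. This exponent is strictly positive on the closed cone $\{k_1,k_2\ge0\}$ away from $(k_1,k_2,\nu)=0$. By homogeneity and compactness, the bracket is at most $e^{-\epsilon(k^2+\nu^2)}$ for all $(r,\lambda)$ near $(t,1)$.

It remains to arrange that every $Q_n$ is a nonnegative form in $f\in\mathbb C^3$. Suppose $r\in[t^{5/4},t]$, $\lambda\ge t^{1/4}$ and $\delta\le1$. The last three terms of $Q_n$ are then $\mathcal O(t^{n/2}\|f\|^2)$, while the first is at least $t^{n/4}\|f\|^2$. Hence $Q_n\ge0$ for $n\ge n_0(t)$.

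For the finitely many other $n$, continuity reduces the claim to strict positivity at $r=t$, $\lambda=1$ and $b_n=b\in[0,\beta_n]$. Write $\tau=t^n$. The matrix of $Q_n$ is then
\[
\begin{pmatrix}\mathsf a&\mathsf e&\mathsf e\\ \mathsf e&\mathsf a&\mathsf d\\ \mathsf e&\mathsf d&\mathsf a\end{pmatrix},\qquad
\begin{aligned}
\mathsf a&=1+2b,\\ \mathsf e&=\tau+b(\tau+\tau^{-1}),\\ \mathsf d&=\tau^2+b(\tau^2+\tau^{-2}).
\end{aligned}
\]
It is positive definite if $\mathsf a>\mathsf d$ and $\mathsf a(\mathsf a+\mathsf d)>2\mathsf e^2$. Since it is affine in $b$, we need only check the endpoints. At $b=0$ both differences equal $1-\tau^2$. At $b=\beta_n$, multiplication by $(1-\tau)(1+\tau^2)$ turns the entries into
\[
\mathsf a=1-\tau+\tau^2+\tau^3,\qquad\mathsf e=\tau+\tau^3,\qquad\mathsf d=\tau+\tau^2-\tau^3+\tau^4 .
\]
For these values $\mathsf a+\mathsf d=(1+\tau^2)^2$, and
\[
\mathsf a-\mathsf d=(1-\tau)^3(1+\tau)>0,\qquad
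\mathsf a(\mathsf a+\mathsf d)-2\mathsf e^2=(1+\tau^2)^2(1-\tau)^2(1+\tau)>0 .
\]
We now fix $\lambda$ close to $1$, $r_0$ close to $t$ and $\delta$ small, and take $K=(1-\lambda)^{-1}$.
\end{proof}

\subsection{Exact expansion}

From now on $r\in(r_0,t)$. For $|v|<t$ and $(z,w)\in\Sigma\times\T$, let
\[
\kappa(v):=\sum_{n\ge1}(t^{-n}-1)v^n,\qquad
\mathcal K(z,w):=\begin{cases}\kappa(w/z),&|z|=1/r,\\-\kappa(z/w),&|z|=r.\end{cases}
\]
The kernel $\mathcal K$ is bounded. On $\Sigma^k\times\T^k$, define
\[
B_\ell(z,w):=\mathcal C(z,w)\prod_{i=1}^k\mathcal K(z_i,w_i)\Big(\frac{w_i}{z_i}\Big)^{\ell}\Big(\frac{w_i-1}{z_i-1}\Big)^{m},\qquad
g_{\pm n}:=q^n(m+e_{\pm n}).
\]
For $k=0$ we read $B_\ell=1$ and $e_n=0$.

\begin{proposition}\label{initial}
For all $V\in\mathbb C^{2N}$,
\begin{multline}\label{expansion}
Z^N_\ell(0,V)=q^{d_\ell}\sum_{k\ge0}\frac1{k!}\int_{\Sigma^k\times\T^k}B_\ell(z,w)\\
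\times\exp\Big(\sum_{n=1}^N\big(n(1-t^n)V_nV_{-n}+g_nV_n+g_{-n}V_{-n}\big)\Big)d\mu(z)\,d\mu(w).
\end{multline}
\end{proposition}

\begin{proof}
By Lemma \ref{energy} with $b_n=0$, the series converges locally uniformly in $V$. Both sides are therefore entire, and it suffices to compare them as formal power series in $V$. We use the free fermions of Appendix \ref{fermions}. In each order in $V$, only finitely many basis vectors of the Fock space contribute, so all sums over modes below are finite.

Write $V(x)=\sum_nV_nx^n$. For $y\in\T^m$ with distinct entries, set
\[
X(y):=\frac1{m!}\int_{\T^m}D_\ell(x)\det[\phi(x_a/y_b)]\prod_ae^{V(x_a)}\,d\mu(x).
\]
Then $X(y)/D_\ell(y)\to Z_\ell^N(0,V)$ as $y\to(1,\dots,1)$. By antisymmetry, we may replace $\det[\phi(x_a/y_b)]/m!$ by $\prod_a\phi(x_a/y_a)$. Let
\[
\tilde\psi(y):=\int_\T\psi(x)\phi(x/y)\,d\mu(x)=\sum_nq^{|n|}y^n\psi_n .
\]
Formulas \eqref{B1} and \eqref{B2}, with $k=0$, give
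\[
X(y)=e^{\sum_{n\ge1}nV_nV_{-n}}\langle\ell+m|G_+(V)\,\tilde\psi(y_m)\cdots\tilde\psi(y_1)\,G_-(V)|\ell\rangle .
\]
Put $U_n:=q^{|n|}V_n$. By \eqref{B3},
\[
\langle\ell+m|G_+(V)=q^{\binom{\ell+m}2}\langle\ell+m|G_+(U)q^{-E},\qquad
G_-(V)|\ell\rangle=q^{\binom\ell2}q^{-E}G_-(U)|\ell\rangle,
\]
and $\tilde\psi(y)=q^{E_+-E_-}\psi(y)q^{E_--E_+}$. Since $E=E_++E_-$, we obtain
\begin{equation}\label{middle}
X(y)=q^{d_\ell}e^{\sum_{n\ge1} nV_nV_{-n}}\langle\ell+m|G_+(U)\,t^{-E_-}\psi(y_m)\cdots\psi(y_1)\,t^{-E_+}G_-(U)|\ell\rangle .
\end{equation}

Next we expand the two diagonal operators. The $\psi^*_{-n}\psi_{-n}$ are commuting projections, so
\[
t^{-E_-}=\prod_{n\ge1}\big(1+(t^{-n}-1)\psi^*_{-n}\psi_{-n}\big).
\]
Multiplying out and extracting the modes by contour integration gives
\[
t^{-E_-}=\sum_{j\ge0}\frac1{j!}\int\prod_{i=1}^j\kappa(w_i/z_i)\;\psi^*(z_1)\cdots\psi^*(z_j)\,\psi(w_j)\cdots\psi(w_1)\,d\mu(z)\,d\mu(w),
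\]
where $|z_i|=1/r$ and $|w_i|=1$. In the same way,
\[
t^{-E_+}=\sum_{j\ge0}\frac1{j!}\int\prod_{i=1}^j\kappa(z_i/w_i)\;\psi(w_1)\cdots\psi(w_j)\,\psi^*(z_j)\cdots\psi^*(z_1)\,d\mu(z)\,d\mu(w),
\]
where now $|z_i|=r$ and $|w_i|=1$.

After substitution in \eqref{middle}, the moduli of the arguments are non-increasing from left to right. Hence \eqref{B1} and \eqref{B2} apply. Reordering the fields as in \eqref{B2} produces one minus sign for each inner $z_i$, which is the sign in $\mathcal K$. The two sums over $j$ combine into $\sum_k\frac1{k!}\int_{\Sigma^k\times\T^k}$. The total exponential factor is
\[
\exp\Big(\sum_{n\ge1}n(V_nV_{-n}-U_nU_{-n})+\sum_bU(y_b)+\sum_i\big(U(w_i)-U(z_i)\big)\Big).
\]
Dividing by $D_\ell(y)$ and letting $y\to(1,\dots,1)$ in each Taylor coefficient gives \eqref{expansion}.
\end{proof}

\section{Integration in $s$}

We now integrate \eqref{heat} from $s=0$ to $s=1$. Define
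\[
u_n(s):=\frac1{1+st^{2n}}\exp\Big(\frac{n(1-t^n)V_nV_{-n}+g_nV_n+g_{-n}V_{-n}-s\gamma_ng_ng_{-n}}{1+st^{2n}}\Big).
\]
Since $n(1-t^n)\gamma_n=t^{2n}$, direct differentiation shows that
\begin{equation}\label{un}
\partial_su_n=-\gamma_n\,\partial_{V_n}\partial_{V_{-n}}u_n .
\end{equation}

\begin{proposition}\label{integrated}
For $s\in[0,1]$ and $V\in\mathbb C^{2N}$,
\begin{equation}\label{solution}
Z^N_\ell(s,V)=q^{d_\ell}\sum_{k\ge0}\frac1{k!}\int_{\Sigma^k\times\T^k}B_\ell(z,w)\prod_{n=1}^Nu_n(s)\,d\mu(z)\,d\mu(w).
\end{equation}
\end{proposition}

\begin{proof}
The exponent of $u_n(s)$ is the sum of $-\frac1nb_n(s)e_ne_{-n}$ and an affine function of $e_n$ and $e_{-n}$, where
\[
b_n(s)=\frac{st^{3n}}{(1-t^n)(1+st^{2n})}.
\]
The function $b_n$ maps $[0,1]$ onto $[0,\beta_n]$. Put $b_n=0$ for $n>N$. Then the hypothesis of Lemma \ref{energy} holds for all $s$ in a connected complex neighborhood $\mathcal U$ of $[0,1]$.

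The affine terms are $\mathcal O(k+1)$, locally uniformly in $(s,V)\in\mathcal U\times\mathbb C^{2N}$. So the $k$-th term of \eqref{solution} is $\mathcal O(e^{\mathcal O(k)-\epsilon k^2})$. The series is thus analytic on $\mathcal U\times\mathbb C^{2N}$ and can be differentiated term by term. By \eqref{un} it satisfies \eqref{heat}, and by Proposition \ref{initial} it equals $Z^N_\ell$ at $s=0$.

Equation \eqref{heat} determines all $s$-derivatives at $s=0$ from the initial value. The two analytic functions therefore coincide.
\end{proof}

Take $s=1$ and $V=V^*$. The exponent of $u_n(1)$ becomes
\begin{equation}\label{exponent}
\frac{2m^2t^{2n}}{n(1-t^n)(1+t^{2n})}+\frac{m\,t^{2n}(e_n+e_{-n})}{n(1+t^{2n})}-\frac{\beta_n}{n}e_ne_{-n}.
\end{equation}
The middle term combines with the last factor of $B_\ell$. This leads to the function
\[
F(z):=(z-1)\exp\Big(\sum_{n\ge1}\frac{t^{2n}(z^n+z^{-n})}{n(1+t^{2n})}\Big),\qquad t^2<|z|<t^{-2}.
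\]
The next lemma plays the role that positivity of the equilibrium density plays in \cite{BCL}.

\begin{lemma}\label{omega}
The function $\omega(z):=q|z|^{-1/2}|F(z)|$ equals $1$ on the circles $|z|=t^{\pm1}$, and $\omega_0:=\max_\T\omega<1$.
\end{lemma}

\begin{proof}
Let $z=e^{i\theta}/t$. Then $\log|z-1|=-\log t-\sum_nt^n\cos(n\theta)/n$. The real part of the exponent in $F$ is $\sum_nt^n\cos(n\theta)/n$. Hence $|F(z)|=1/t$ and $\omega(z)=1$. The other circle follows from $\omega(1/z)=\omega(z)$.

The function $\log\omega$ is subharmonic. It is not constant, because $\omega(1)=0$. By the maximum principle, $\omega<1$ between the two circles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{omega}, we can fix $r\in(r_0,t)$ so close to $t$ that $\omega\ge\omega_0^{1/2}$ on $\Sigma$.

We have $|e_{\pm n}|\le2kr^{-n}$ and $r>t^{5/4}$. So \eqref{exponent} is summable in $n$, and its middle terms contribute $\mathcal O(mk)$ uniformly in $N$. By Lemma \ref{energy} and dominated convergence, we may let $N\to\infty$ in \eqref{solution}.

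Put $\nu=\ell+\frac{m-1}2$, so that $2d_\ell=2\nu^2+\frac{m^2-1}2$. We collect all terms proportional to $m^2$ in Lemma \ref{reduction} and \eqref{exponent}. Their total coefficient is
\begin{multline}\label{logC}
\frac{\log q}2-\sum_{n\ge1}\frac{t^n}{n(1-t^n)}+\sum_{n\ge1}\frac{2t^{2n}}{n(1-t^n)(1+t^{2n})}\\
=\frac{\log q}2-\sum_{n\ge1}\frac{t^n(1-t^n)}{n(1+t^{2n})}=-\log C(\Delta).
\end{multline}
The last step uses $\frac{\tau(1-\tau)}{1+\tau^2}=\frac{\tau-\tau^2-\tau^3+\tau^4}{1-\tau^4}$. We arrive at the exact formula
\begin{equation}\label{series}
P_\Delta(m)=\frac{q^{-1/2}\,C(\Delta)^{-m^2}}{\Theta\,(-t^2;t^2)_\infty}\sum_{\nu\in\Z+\frac{m-1}2}\ \sum_{k\ge0}\frac{q^{2\nu^2}}{k!}\,I_{\nu,k},
\end{equation}
where $I_{\nu,0}=1$ and
\[
I_{\nu,k}=\int_{\Sigma^k\times\T^k}\mathcal C(z,w)\,e^{-\sum_{n\ge1}\frac{\beta_n}ne_ne_{-n}}\prod_{i=1}^k\mathcal K(z_i,w_i)\Big(\frac{w_i}{z_i}\Big)^\ell\Big(\frac{F(w_i)}{F(z_i)}\Big)^m d\mu(z)\,d\mu(w).
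\]
For $z\in\Sigma$ and $w\in\T$,
\[
\Big|\Big(\frac wz\Big)^\ell\Big(\frac{F(w)}{F(z)}\Big)^m\Big|=|z|^{-\nu-\frac12}\Big(\frac{\omega(w)}{\omega(z)}\Big)^m\le|z|^{-\nu-\frac12}\,\omega_0^{m/2}.
\]
Lemma \ref{energy} therefore gives
\[
q^{2\nu^2}|I_{\nu,k}|\le\big(2K\,\omega_0^{m/2}\sup|\mathcal K|\big)^ke^{-\epsilon(k^2+\nu^2)} .
\]
Hence the double sum in \eqref{series} equals $\sum_\nu q^{2\nu^2}+\mathcal O(\omega_0^{m/2})$.

It remains to simplify the constant. We have $\Theta\,(-t^2;t^2)_\infty=2(-t;t)_\infty(t^4;t^4)_\infty$. By Jacobi's triple product,
\[
\sum_{\nu\in\Z+\frac12}q^{2\nu^2-\frac12}=2(t^4;t^4)_\infty(-t^2;t^2)_\infty,\qquad
\sum_{\nu\in\Z}q^{2\nu^2}=(t^2;t^2)_\infty(-t;t^2)_\infty^2 .
\]
These give the two values of $A_m$.
\end{proof}

\section{Proof of Theorem \ref{xxx}}

We first compute the limit of the rate. Let $f(x)=e^{-x}(1-e^{-x})/(1+e^{-2x})$. The last series in \eqref{logC} is a Riemann sum for $\int_0^\infty f(x)\,dx/x$, with mesh $-\log t$. Moreover
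\[
f(x)=\sum_{j\ge0}e^{-4jx}\big(e^{-x}-e^{-2x}-e^{-3x}+e^{-4x}\big),
\]
and each summand is nonnegative. Frullani's integral gives
\begin{equation}\label{limitC}
\lim_{\Delta\downarrow1}C(\Delta)=\prod_{j\ge0}\frac{(4j+2)(4j+3)}{(4j+1)(4j+4)}=\frac{\Gamma(1/4)}{\Gamma(1/2)\Gamma(3/4)}=C(1),
\end{equation}
with $C(1)$ as in \eqref{klns}.

We must exchange the limits $\Delta\downarrow1$ and $m\to\infty$. To do so we confine the problem to a box of side $\mathcal O(m)$, where the dependence on $\Delta$ is easy to bound. Since $P_\Delta(m)$ decreases in $m$, it is enough to treat $m=2k$.

\paragraph{Height functions.}
Consider the cylinder $(\Z/L\Z)\times\{-M,\dots,M\}$ with $L$ even. A height function is an integer-valued $h$ with $h(i,j)\equiv i+j$ mod $2$ which changes by $\pm1$ between nearest neighbors. Let $\bc=\sqrt{2+2\Delta}\ge2$. Give $h$ the weight $\bc^{\mathcal N(h)}$, where $\mathcal N(h)$ counts the unit squares on which $h$ takes only two values. Write $\W(\mathcal A)$ for the total weight of a finite set $\mathcal A$ of height functions. Put
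\[
\mathcal Z=\W(h(0,0)=0),\qquad I=\{-k,\dots,k\}\times\{0\},\qquad\mathcal E=\{h(i,0)=i\text{ for }|i|\le k\}.
\]

This is the six-vertex model with weights $(1,1,\bc)$ and zero flux. Its transfer matrix is symmetric and primitive. It commutes with the operator obtained from $H$ by changing the signs of $\sigma^x_j$ and $\sigma^y_j$ for odd $j$ \cite{Bax}. That operator has nonpositive off-diagonal entries, so its ground state is the Perron--Frobenius vector. The sign change does not affect the $\sigma^z_j$. Hence
\begin{equation}\label{sixv}
P_\Delta(2k)=\lim_{L\to\infty}\lim_{M\to\infty}\W(\mathcal E)/\mathcal Z .
\end{equation}

Up to a constant factor, the weight of $h$ is $\prod\bc^{-|h(u)-h(v)|/2}$, with the product over diagonals $uv$ of unit squares. It is therefore log-supermodular for pointwise maximum and minimum. This gives the FKG inequality and monotonicity in the boundary conditions. It also gives the Ahlswede--Daykin inequality \cite{AD}
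\begin{equation}\label{AD}
\W(\mathcal A)\W(\mathcal B)\le\W(\mathcal A\vee\mathcal B)\W(\mathcal A\wedge\mathcal B),
\end{equation}
where $\mathcal A\vee\mathcal B=\{h\vee h':h\in\mathcal A,\,h'\in\mathcal B\}$, and similarly for $\wedge$.

Let $\Lambda_n=[-n,n]^2\cap\Z^2$. Let $\mathcal F$ be the event that $h\in\{0,1\}$ on the $8n$ sites of $\partial\Lambda_n$; parity then determines these values. Let $\PP_{n,\bc}$ be the law of $h$ in $\Lambda_n$ given $\mathcal F$. It does not depend on $L$ or $M$.

\begin{lemma}\label{local}
Let $n>k$ and $\mathfrak b=\PP_{n,\bc}(h\ge k+2\text{ on }I)$. If $\mathfrak b>0$, then
\[
2^{-8n}\,\PP_{n,\bc}(\mathcal E)\le P_\Delta(2k)\le(n+2)^2\,2^{8n}\,\mathfrak b^{-2}\,\PP_{n,\bc}(\mathcal E).
\]
\end{lemma}

\begin{proof}
Let $\W_\xi$ be the total weight of the height functions equal to $\xi$ on $\partial\Lambda_n$. For $j\in\Z$, the reflection $h\mapsto2j-h$ preserves weights. By \eqref{AD},
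\[
\W_\xi^2=\W_\xi\W_{2j-\xi}\le\W_{j+|\xi-j|}\W_{j-|\xi-j|}=\W_{j+|\xi-j|}^2 .
\]
Repeating this with $j=\min\xi+1$ reduces $\xi$ to a pattern with two values. After a shift or a reflection we get $\W_\xi\le\W(\mathcal F)$. Up to even shifts there are at most $2^{8n}$ patterns, and their weights sum to $\mathcal Z$. Thus
\begin{equation}\label{flat}
\W(\mathcal F)\ge2^{-8n}\mathcal Z .
\end{equation}
The lower bound follows from \eqref{sixv} and $\W(\mathcal E)\ge\W(\mathcal F)\PP_{n,\bc}(\mathcal E)$.

For the upper bound, let
\[
\mathcal B^\pm=\mathcal F\cap\{\pm h\ge k\text{ on }I\},\qquad\mathcal E'=\mathcal E\cap\{h\le1\text{ on }\partial\Lambda_n\}.
\]
Clearly $\W(\mathcal B^+)\ge\mathfrak b\,\W(\mathcal F)$. The same bound holds for $\mathcal B^-$: apply $h\mapsto2-h$, which turns the boundary values into $\{1,2\}$, and use monotonicity.

We have $\mathcal E\wedge\mathcal B^+\subset\mathcal E'$ and $\mathcal E'\vee\mathcal B^-\subset\mathcal E\cap\mathcal F$. On each of $\mathcal E\vee\mathcal B^+$ and $\mathcal E'\wedge\mathcal B^-$, the height $h(0,0)$ takes at most $n+2$ values. So each of these two sets has weight at most $(n+2)\mathcal Z$. Two applications of \eqref{AD} give
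\[
\W(\mathcal E)\,\mathfrak b^2\,\W(\mathcal F)^2\le(n+2)^2\mathcal Z^2\,\W(\mathcal F)\,\PP_{n,\bc}(\mathcal E).
\]
We conclude with \eqref{flat} and \eqref{sixv}.
\end{proof}

\paragraph{The cost of the barrier.}
A \emph{circuit} is a simple closed nearest-neighbor path, and a \emph{domain} is the region enclosed by a circuit. Write $\PP_D$ for the measure with $\bc=2$ in the domain $D$, with boundary values in $\{0,1\}$. We use the annulus circuit estimate of Duminil-Copin, Karrila, Manolescu and Oulamara.

\begin{theorem}[From \cite{DKMO}]\label{rsw}
There are $p\in(0,1)$ and an integer $a_0\geq 2$ such that the following holds for all integers $a\ge a_0$, all $v\in\Z^2$ and all domains $D\supset v+\Lambda_{2a}$. With $\PP_D$-probability at least $p$, the annulus $v+(\Lambda_{2a}\setminus\Lambda_a)$ contains a circuit surrounding $v+\Lambda_a$ on which $h\ge2$.
\end{theorem}

\begin{lemma}\label{barrier}
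For every $\varepsilon>0$ there is an integer $R\ge2$ such that, for all large $k$,
\[
\PP_{Rk,2}(h\ge k+2\text{ on }I)\ge e^{-\varepsilon k^2}.
\]
\end{lemma}

\begin{proof}
For $n\ge k$, let $\Pi(n,j)$ be the infimum of $\PP_D(h\ge j\text{ on }I)$ over all domains whose interior contains $\Lambda_n$. It is nondecreasing in $n$ and nonincreasing in $j$. Reflection and monotonicity give $\PP_D(h(u)\ge0)\ge\frac12$ for every site $u$. By FKG, $\Pi(n,0)\ge2^{-2k-1}$.

We claim that
\begin{equation}\label{step}
\Pi(n+5a,j+2)\ge p^{36n/a}\,\Pi(n,j),\qquad a_0\le a\le n .
\end{equation}
Cover $\partial\Lambda_{n+3a}$ by at most $36n/a$ squares $v+\Lambda_a$ centered on it. By Theorem \ref{rsw} and FKG, all the corresponding circuits exist with probability at least $p^{36n/a}$. On this event, every path from $\Lambda_{n+1}$ to the complement of $\Lambda_{n+5a}$ meets one of them, even if diagonal steps are allowed. So some circuit in $\Lambda_{n+5a}$ on which $h\ge2$ surrounds $\Lambda_n$.

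Condition on the outermost such circuit, and on the heights on it and outside it. The boundary values for the enclosed domain are then at least $2$. By monotonicity, the conditional law inside dominates the law with boundary values $\{2,3\}$. This proves \eqref{step}.

Now fix an integer $S\ge1$. Put $g=\lceil(k+2)/(2S)\rceil$ and $n_i=10a_0k\,2^i$, and take $k$ large so that $g\le k$. For $0\le i<S$, apply \eqref{step} $g$ times, starting from $n=n_i$ and using $a=\lfloor n_i/(5g)\rfloor\ge a_0$. Throughout, $n\le2n_i$ and hence $n/a\le20g$. Therefore
\[
\Pi(n_{i+1},j+2g)\ge p^{720g^2}\,\Pi(n_i,j).
\]
It follows that $\Pi(n_S,k+2)\ge p^{720g^2S}\,2^{-2k-1}$. As $k\to\infty$, $g^2S/k^2\to1/(4S)$. It suffices to take $S>180|\log p|/\varepsilon$ and $R=10a_02^S+1$.
\end{proof}

\paragraph{Conclusion of the proof.}
Fix $\varepsilon>0$, take $R$ from Lemma \ref{barrier}, and let $n=Rk$. The box $\Lambda_n$ contains $4n^2$ unit squares. So the density of $\PP_{n,\bc}$ with respect to $\PP_{n,2}$ lies between $(\bc/2)^{-4n^2}$ and $(\bc/2)^{4n^2}$. Lemmas \ref{local} and \ref{barrier} then give, for every $\Delta\ge1$ and all large $k$,
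\[
\big|\log P_\Delta(2k)-\log\PP_{Rk,2}(\mathcal E)\big|\le2\varepsilon k^2+12R^2k^2\log(\bc/2)+\mathcal O(k).
\]
Use this once for $\Delta=1$ and once for some $\Delta>1$. By Theorem \ref{main},
\[
\limsup_{k\to\infty}\Big|\frac{\log P_1(2k)}{(2k)^2}+\log C(\Delta)\Big|\le\varepsilon+3R^2\log(\bc/2).
\]
The integer $R$ does not depend on $\Delta$. Let $\Delta\downarrow1$, so that $\bc\downarrow2$, and then let $\varepsilon\downarrow0$. In view of \eqref{limitC}, Theorem \ref{xxx} follows. \qed

\appendix

\section{The Frobenius determinant}

Let $\theta(z)=(z;t)_\infty(t/z;t)_\infty$. Ramanujan's ${}_1\psi_1$ summation gives
\[
\rho(x)=\sum_{n\in\Z}\frac{(qx)^n}{1+t^n}=\frac{(t;t)_\infty^2\,\theta(-qx)}{\theta(-1)\,\theta(qx)} .
\]
Frobenius' elliptic version of Cauchy's determinant \cite{Fro} then reads
\[
\det[\rho(x_a/y_b)]=\frac{\theta\big({-q^m}\prod_ax_a/y_a\big)}{\theta(-1)}\,q^{\binom m2}D_0(x)D_0(y^{-1})\prod_{a,b}\frac{(tx_a/x_b;t)_\infty(ty_a/y_b;t)_\infty}{\theta(qx_a/y_b)} .
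\]
Jacobi's triple product states that $(t;t)_\infty\theta(-z)=\sum_\ell t^{\binom\ell2}z^\ell$. Since $\ell(\ell-1)+m\ell+\binom m2=d_\ell$, we obtain
\begin{equation}\label{frob}
\det[\rho(x_a/y_b)]=\frac1\Theta\sum_{\ell\in\Z}q^{d_\ell}D_\ell(x)D_\ell(y^{-1})\prod_{a,b}\frac{(tx_a/x_b;t)_\infty(ty_a/y_b;t)_\infty}{(qx_a/y_b;t)_\infty(qy_b/x_a;t)_\infty}.
\end{equation}

\section{Free fermions}\label{fermions}

We collect standard facts about the fermionic Fock space; see \cite{MJD}. The operators $\psi_n$ and $\psi_n^*$ create and remove a particle at $n\in\Z$, and they satisfy the canonical anticommutation relations. In the state $|\ell\rangle$ exactly the sites $n<\ell$ are occupied, and $\psi_\ell|\ell\rangle=|\ell+1\rangle$. Let
\[
\psi(z)=\sum_n\psi_nz^n,\qquad\psi^*(z)=\sum_n\psi^*_nz^{-n},\qquad J_n=\sum_j\psi_j\psi^*_{j+n}\quad(n\ne0),
\]
\[
G_+(V)=\exp\Big(\sum_{n\ge1}V_nJ_n\Big),\qquad G_-(V)=\exp\Big(-\sum_{n\ge1}V_{-n}J_{-n}\Big).
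\]
One has
\[
[J_n,J_{n'}]=n\delta_{n,-n'},\qquad[J_n,\psi(z)]=z^n\psi(z),\qquad[J_n,\psi^*(z)]=-z^n\psi^*(z),
\]
and $J_n|\ell\rangle=0=\langle\ell|J_{-n}$ for $n\ge1$. Consequently, if $O$ is a product of fields $\psi(u_j)$ and $\psi^*(z_i)$, then
\begin{equation}\label{B1}
\langle\ell+m|G_+(V)\,O\,G_-(V)|\ell\rangle=e^{-\sum_{n\ge1}nV_nV_{-n}+\sum_jV(u_j)-\sum_iV(z_i)}\langle\ell+m|O|\ell\rangle .
\end{equation}
Wick's theorem gives the identity of rational functions
\begin{multline}\label{B2}
\langle\ell+m|\prod_{i=1}^k\big(\psi^*(z_i)\psi(w_i)\big)\,\psi(y_m)\cdots\psi(y_1)|\ell\rangle\\
=D_\ell(y)\,\det\Big[\frac{z_i}{z_i-w_j}\Big]\prod_{i=1}^k\Big(\frac{w_i}{z_i}\Big)^\ell\prod_{b=1}^m\frac{w_i-y_b}{z_i-y_b}.
\end{multline}
Permuting the fields multiplies this function by the sign of the permutation. The series in the modes converges to it whenever, in each pair consisting of a $\psi$ and a $\psi^*$, the field on the left has the argument of strictly larger modulus.

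Finally, let $E_+=\sum_{n\ge1}n\psi_n\psi_n^*$, $E_-=\sum_{n\ge1}n\psi^*_{-n}\psi_{-n}$ and $E=E_++E_-$. These operators are diagonal in the occupation basis, and
\begin{equation}\label{B3}
E|\ell\rangle=\binom\ell2|\ell\rangle,\qquad q^EJ_nq^{-E}=q^{-n}J_n,\qquad q^{E_+-E_-}\psi_nq^{E_--E_+}=q^{|n|}\psi_n .
\end{equation}

\end{document}
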